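\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\cD}{{\mathcal D}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cyc}{Cyc}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Char}{char}

\title{Realising Brauer classes as abelian crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Amitsur asked whether every central simple algebra is split by an abelian extension of its centre. If the centre contains a primitive $m$th root of unity, the Merkurjev--Suslin theorem gives a positive answer in exponent $m$. We prove that in this situation every algebra of exponent dividing $m^2$ is split by a Kummer extension of exponent dividing $m$, and that $m^2$ is optimal. More generally, a Brauer class has an abelian splitting field whenever its $m$th multiple is a sum of cyclic classes. As a consequence, every algebra of exponent dividing $120$, over any field, has an abelian splitting field.
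\end{abstract}

\section*{Introduction}

Let $K$ be a field and let $M$ be a finite Galois module killed by an integer $n$ invertible in $K$. The pairing of Tate duality,
\begin{equation}
\label{eq:cup}
H^1(G_K,M)\times H^1(G_K,M^{\vee})\longrightarrow H^2(G_K,\mu_n)\cong\Br(K)[n],
\end{equation}
presents its values as crossed products whose groups are usually non-abelian. For $M$ of prime order, Newton \cite{Newton} replaces these crossed products by explicit algebras of least possible degree. One can try instead to simplify the group. This leads to Amitsur's question \cite[Question 1]{Amitsur}: \emph{is every class in $\Br(K)$ split by an abelian extension of $K$?}

The answer is yes for sums of cyclic classes. This covers $\Br(K)[n]$ when $K$ contains a primitive $n$th root of unity, by Merkurjev and Suslin \cite{MS}. It also covers $\Br(K)[30]$ for every $K$, by further work of Merkurjev \cite{Merkurjev83} and Matzri \cite{Matzri}. Belmans and Van den Bergh \cite{BV} have recently shown that algebras of degree $5$ are themselves cyclic. In general, adjoining roots of unity before applying \cite{MS} gives only a metabelian splitting field. See \cite[\S\S2--3]{ABGV} for a survey.

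Our main result, Theorem \ref{mainthm}, shows that a sum of cyclic classes can be divided by $m$ without losing the existence of an abelian splitting field, provided that $K$ contains a primitive $m$th root of unity. It has the following consequences.
\begin{enumerate}
\item Over such a field, every class of exponent dividing $m^2$ is split by a Kummer extension $K(\sqrt[m]{c_1},\ldots,\sqrt[m]{c_r})$. If $m$ is even, every class of exponent dividing $2m^2$ is split by an abelian extension.
\item Over an arbitrary field, every class of exponent dividing $120$ is split by an abelian extension.
\end{enumerate}
For instance, the generic division algebra of degree $8$ over $\bbQ$, which is not a crossed product \cite{Amitsur72}, is similar to an abelian crossed product. The same holds for every value of \eqref{eq:cup} when $n=p^2$ and $\mu_p\subset K$, whatever the action on $M$.

These results fall short of a full answer to Amitsur's question. They do not treat general classes of exponent $p^3$, for $p$ odd, when $K$ contains only $\mu_p$, and they give nothing new in prime exponent.

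The proof uses the norm residue theorem in degree three to construct a factor set. The fact that this theorem controls the kernel of inflation from an abelian quotient of $G_K$ was exploited, for a different purpose, by Chebolu, Efrat and Min\'a\v{c} \cite{CEM}.

\section{The norm residue theorem and cyclic classes}

Except in Corollary \ref{all fields}, the field $K$ is assumed to contain a primitive $m$th root of unity. In particular, $\Char(K)$ does not divide $m$. Our notation is as follows.

\medskip
\begin{tabular}{ll}
$K_s$, $G_K$ & a separable closure of $K$ and its Galois group\\
$\zeta$ & a fixed primitive $m$th root of unity in $K$\\
$\iota$ & the embedding $\bbZ/m\to K^*$ given by $k\mapsto\zeta^k$\\
$\kappa_a$ & for $a\in K^*$, the character $G_K\to\bbZ/m$ defined by\\
 & $s(\sqrt[m]{a})=\zeta^{\kappa_a(s)}\sqrt[m]{a}$.
\end{tabular}
\medskip

Cochains are continuous and inhomogeneous. We write all groups of cochains additively, even when their values lie in a multiplicative group, and we identify a cochain on a quotient of $G_K$ with its inflation. The cup-product of an $i$-cochain $f$ and a $j$-cochain $g$ is
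\[
(f\cup g)(s_1,\ldots,s_{i+j})=f(s_1,\ldots,s_i)\cdot s_1\cdots s_i\,g(s_{i+1},\ldots,s_{i+j}).
\]
Here the dot is multiplication in $\bbZ/m$, or the action of $\bbZ$ on an abelian group, on either side. The cup-product is bilinear and associative on cochains, and
\begin{equation}
\label{eq:Leibniz}
d(f\cup g)=df\cup g+(-1)^if\cup dg.
\end{equation}

We need two cases of the norm residue theorem.

\begin{theorem}[Merkurjev--Suslin \cite{MS}, Rost--Voevodsky \cite{Voevodsky}]
\label{NR}
Let $V=K^*/K^{*m}$.
\begin{enumerate}
\item The classes of the cocycles $\kappa_a\cup\kappa_b$ generate $H^2(G_K,\bbZ/m)$.
\item The kernel of the homomorphism
\[
V\otimes V\otimes V\to H^3(G_K,\bbZ/m),\qquad a\otimes b\otimes c\mapsto[\kappa_a\cup\kappa_b\cup\kappa_c],
\]
is generated by the tensors $u\otimes(1-u)\otimes c$ and $c\otimes u\otimes(1-u)$, where $u\in K\setminus\{0,1\}$ and $c\in K^*$.
\end{enumerate}
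\end{theorem}

The second statement is the injectivity of $K_3^M(K)/m\to H^3(G_K,\mu_m^{\otimes3})$, with $\mu_m$ identified with $\bbZ/m$ by $\zeta$.

\begin{definition}
Let $\psi:G_K\to\bbQ/\bbZ$ be a character. Let $\hat\psi$ be its lift with values in $\bbQ\cap[0,1)$ and put $e_\psi=d\hat\psi$. This is an integer-valued $2$-cocycle on $G_K/\ker\psi$. For $a\in K^*$, the \emph{cyclic class} $(\psi,a)$ is the class of $e_\psi\cup a$ in $H^2(G_K,K_s^*)=\Br(K)$. The subgroup generated by all cyclic classes is denoted by $\Cyc(K)$.
\end{definition}

The class $(\psi,a)$ is bilinear in $\psi$ and $a$, and it is split by the fixed field of $\ker\psi$; see \cite[XIV, \S1]{Serre}.

\begin{lemma}
\label{m torsion}
Every element of $\Br(K)[m]$ is a sum of cyclic classes $(\frac1m\kappa_b,a)$ with $a,b\in K^*$. In particular, it is split by adjoining finitely many $m$th roots of elements of $K^*$.
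\end{lemma}

\begin{proof}
The map $\iota$ identifies $H^2(G_K,\bbZ/m)$ with $\Br(K)[m]$. Put $\psi=\frac1m\kappa_b$, so that $m\hat\psi$ is an integer-valued lift of $\kappa_b$. Regard $x=\sqrt[m]{a}$ as a $0$-cochain. Then $dx=\iota\kappa_a$, and \eqref{eq:Leibniz} gives
\[
d(m\hat\psi\cup x)=e_\psi\cup a-\iota(\kappa_b\cup\kappa_a).
\]
So $\iota(\kappa_b\cup\kappa_a)$ represents $(\psi,a)$, and Theorem \ref{NR}(1) applies.
\end{proof}

A standard corestriction argument, of the kind used in \cite{Merkurjev83,Merkurjev85}, gains a factor of $2$.

\begin{lemma}
\label{2m torsion}
If $m$ is even, then $\Br(K)[2m]\subset\Cyc(K)$.
\end{lemma}

\begin{proof}
Let $\xi$ be a square root of $\zeta$. It is a primitive $2m$th root of unity. If $\xi\in K$, we apply Lemma \ref{m torsion} with $2m$ in place of $m$. Otherwise, let $K'=K(\xi)$ and let $\chi:G_K\to\bbZ/2$ be the character of $K'/K$. Identify the group $\mu_{2m}$ with $\bbZ/2m$ by $\xi$. An element $s\in G_K$ acts on $\mu_{2m}$ as $1+m\chi(s)$. Since $m$ is even, it acts trivially on $\mu_{2m}^{\otimes2}$.

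Let $\alpha\in\Br(K)[2m]=H^2(G_K,\mu_{2m})$, and let $\bar\alpha$ be its image in $H^2(G_K,\bbZ/m)$. Each $\kappa_a\cup\kappa_b$ lifts to a cocycle with values in $\mu_{2m}^{\otimes2}$. By Theorem \ref{NR}(1), the class $\bar\alpha$ is therefore the reduction of a cocycle $z$ with values in the trivial module $\bbZ/2m$. Viewed instead as a cochain with values in $\mu_{2m}$, the function $z$ has coboundary
\[
(s_1,s_2,s_3)\longmapsto m\chi(s_1)z(s_2,s_3).
\]
Thus the connecting map of $0\to\bbZ/2\to\mu_{2m}\to\bbZ/m\to0$ sends $\bar\alpha$ to $\chi\cup\gamma$, where $\gamma$ is the reduction of $\bar\alpha$ modulo $2$. As $\bar\alpha$ comes from $\alpha$, we get $\chi\cup\gamma=0$. Note that $\gamma$ is the element $m\alpha$ of $\Br(K)[2]$. The cohomology sequence of
\[
0\to\bbZ/2\to(\bbZ/2)[\Gal(K'/K)]\to\bbZ/2\to0,
\]
together with Shapiro's lemma, now shows that $m\alpha=\Cor_{K'/K}(\gamma')$ for some $\gamma'\in\Br(K')[2]$.

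The class $\gamma'$ is a sum of quaternion classes $(x,y)_2$ with $x,y\in K'^*$. Following Bass and Tate \cite{BassTate}, we can take one entry of each to lie in $K^*$. Indeed, if $x,y\notin K$, write $y=c_0+c_1x$ with $c_0\in K$ and $c_1\in K^*$. If $c_0=0$, then $(x,y)_2=(x,-c_1)_2$. If $c_0\neq0$, then the Steinberg relation for $-c_1x/c_0$ gives
\[
(x,y)_2=(x,c_0)_2+(y/c_0,-c_0/c_1)_2.
\]
Because $\xi\in K'$, every quadratic character of $G_{K'}$ is $m$ times a character. Hence $\gamma'=m\sum_j(\psi_j,a_j)$, where the $\psi_j$ are characters of $G_{K'}$ and the $a_j$ lie in $K^*$. The projection formula yields
\[
m\Bigl(\alpha-\sum_j(\Cor_{K'/K}\psi_j,a_j)\Bigr)=0,
\]
and Lemma \ref{m torsion} finishes the proof.
\end{proof}

We can now state the main result. Its proof occupies Sections \ref{obstruction} to \ref{factor set}.

\begin{theorem}
\label{mainthm}
Let $K$ be a field containing a primitive $m$th root of unity. Let $\alpha\in\Br(K)$ and suppose that
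\[
m\alpha=\sum_{i=1}^{h}(\psi_i,a_i),
\]
where $a_i\in K^*$ and the characters $\psi_i$ have arbitrary orders. Let $E$ be the fixed field of $\bigcap_i\ker\psi_i$. Then there exist $c_1,\ldots,c_r\in K^*$ such that $\alpha$ is split by
\[
L=E(\sqrt[m]{c_1},\ldots,\sqrt[m]{c_r}).
\]
In particular, $\alpha$ is the class of a crossed product for the abelian extension $L/K$.
\end{theorem}

\begin{corollary}
\label{square}
Let $K$ contain a primitive $m$th root of unity.
\begin{enumerate}
\item Every element of $\Br(K)[m^2]$ is split by a field $K(\sqrt[m]{c_1},\ldots,\sqrt[m]{c_r})$ with $c_i\in K^*$.
\item If $m$ is even, every element of $\Br(K)[2m^2]$ is split by an abelian extension of $K$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $m^2\alpha=0$, then Lemma \ref{m torsion} expresses $m\alpha$ as in Theorem \ref{mainthm}, with $E$ generated by $m$th roots of elements of $K^*$. If $m$ is even and $2m^2\alpha=0$, then $m\alpha\in\Cyc(K)$ by Lemma \ref{2m torsion}.
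\end{proof}

\begin{corollary}
\label{all fields}
Let $K$ be any field. Every element of $\Br(K)[120]$ is split by an abelian extension of $K$.
\end{corollary}

\begin{proof}
A compositum of abelian extensions is abelian, so it is enough to treat $\Br(K)[8]$, $\Br(K)[3]$ and $\Br(K)[5]$ separately. The last two groups are generated by cyclic classes over every field, by \cite{Merkurjev83,Matzri}; see \cite[\S3]{ABGV}. If $\Char(K)=2$, so is the first, by Albert's theorem that in characteristic $p$ every $p$-primary Brauer class is cyclic \cite[VII, Theorem 31]{Albert}. If $\Char(K)\neq2$, apply Corollary \ref{square}(2) with $m=2$.
\end{proof}

\section{Computing the obstruction}
\label{obstruction}

Fix $\alpha$, $\psi_i$, $a_i$ and $E$ as in Theorem \ref{mainthm}. Write $e_i=e_{\psi_i}$, and let $\bar e_i$ be the reduction of $e_i$ modulo $m$. Call a subfield of $K_s$ \emph{admissible} if it is obtained from $E$ by adjoining finitely many $m$th roots of elements of $K^*$. Admissible fields are abelian over $K$, and a compositum of two of them is admissible.

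The factor set $\sum_ie_i\cup a_i$ represents $m\alpha$. Its values lie in $K^*$, so we can take their $m$th roots in an admissible field. The result need not be a cocycle.

\begin{definition}
Choose $x_i\in K_s$ with $x_i^m=a_i$, and put
\[
\lambda=\sum_ie_i\cup x_i,\qquad \omega=\sum_i\bar e_i\cup\kappa_{a_i}.
\]
\end{definition}

If $L$ is an admissible field containing the $x_i$, then $\lambda$ is a $2$-cochain on $\Gal(L/K)$ with values in $L^*$.

\begin{lemma}
\label{dlambda}
The cochain $m\lambda$ is a cocycle representing $m\alpha$, and $d\lambda=\iota\omega$. The class of $\omega$ in $H^3(G_K,\bbZ/m)$ is zero.
\end{lemma}

\begin{proof}
We have $m\lambda=\sum_ie_i\cup a_i$. Since $de_i=0$ and $dx_i=\iota\kappa_{a_i}$, equation \eqref{eq:Leibniz} gives $d\lambda=\iota\omega$. These two facts say that $[\omega]=\partial(m\alpha)$ in the exact Kummer sequence
\[
\Br(K)\xrightarrow{\ m\ }\Br(K)\xrightarrow{\ \partial\ }H^3(G_K,\bbZ/m).
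\]
Therefore $[\omega]=0$.
\end{proof}

Thus $\lambda$ can be corrected to a cocycle by a $\mu_m$-valued cochain on $G_K$. However, that cochain need not factor through an abelian quotient. We will instead make a correction on $\Gal(L/K)$, for an admissible field $L$, and allow its values to lie in $L^*$.

\section{Finding relations}

\begin{definition}
A \emph{relation} is a $2$-cocycle $G_K\times G_K\to\bbZ/m$ which factors through the Galois group of an admissible field and whose class in $H^2(G_K,\bbZ/m)$ is zero.
\end{definition}

For example, $\kappa_u\cup\kappa_{1-u}$ is a relation for every $u\in K\setminus\{0,1\}$. The next proposition is an equality of cochains, not only of cohomology classes.

\begin{proposition}
\label{decomposition}
There are finitely many relations $\rho_j,\rho'_k$ and elements $c_j,c'_k\in K^*$ such that
\[
\omega=\sum_j\rho_j\cup\kappa_{c_j}+\sum_k\kappa_{c'_k}\cup\rho'_k.
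\]
\end{proposition}

\begin{proof}
By Theorem \ref{NR}(1), for each $i$ there are finitely many $b_{i\ell},b'_{i\ell}\in K^*$ such that
\[
\sigma_i=\bar e_i-\sum_\ell\kappa_{b_{i\ell}}\cup\kappa_{b'_{i\ell}}
\]
is a coboundary on $G_K$. The cocycle $\bar e_i$ factors through $\Gal(E/K)$, so $\sigma_i$ is a relation.

The function $\kappa_a(s_1)\kappa_b(s_2)\kappa_c(s_3)$ is trilinear in $a,b,c\in V$. Hence there is a homomorphism
\[
F:V\otimes V\otimes V\to Z^3(G_K,\bbZ/m),\qquad a\otimes b\otimes c\mapsto\kappa_a\cup\kappa_b\cup\kappa_c.
\]
Put $\tau=\sum_{i,\ell}b_{i\ell}\otimes b'_{i\ell}\otimes a_i$. Then
\begin{equation}
\label{eq:omega}
\omega=\sum_i\sigma_i\cup\kappa_{a_i}+F(\tau).
\end{equation}
The classes of $\omega$ and of the $\sigma_i$ vanish, so the class of $F(\tau)$ vanishes. By Theorem \ref{NR}(2), we can write
\[
\tau=\sum_ju_j\otimes(1-u_j)\otimes c_j+\sum_kc'_k\otimes v_k\otimes(1-v_k),
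\]
where integer coefficients have been absorbed into the $c_j$ and $c'_k$. Applying $F$ gives
\[
F(\tau)=\sum_j(\kappa_{u_j}\cup\kappa_{1-u_j})\cup\kappa_{c_j}
+\sum_k\kappa_{c'_k}\cup(\kappa_{v_k}\cup\kappa_{1-v_k}).
\]
Each bracket is a relation. Substituting into \eqref{eq:omega} and renumbering proves the proposition.
\end{proof}

\section{A correction term}

In this section $L$ is an admissible field and $\Gamma=\Gal(L/K)$. Let $\rho$ be a relation which factors through $\Gamma$.

\begin{lemma}
\label{eta w}
There exist $\eta\in C^1(\Gamma,L^*)$ and $w\in L^*$ such that
\[
d\eta=\iota\rho\qquad\text{and}\qquad dw=m\eta.
\]
\end{lemma}

\begin{proof}
The class of $\iota\rho$ is zero in $\Br(K)$. The inflation map $H^2(\Gamma,L^*)\to\Br(K)$ is injective, so $\eta$ exists. Next, $d(m\eta)=m\iota\rho=0$. Hilbert's Theorem 90 says that $H^1(\Gamma,L^*)=0$, so $w$ exists.
\end{proof}

Let $\kappa:\Gamma\to\bbZ/m$ be a character, and let $\tilde\kappa$ be its lift with values in $\{0,\ldots,m-1\}$. Then $d\tilde\kappa=me$ for an integer-valued $2$-cocycle $e$ on $\Gamma$.

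\begin{definition}
\label{theta}
With $\eta$ and $w$ as in Lemma \ref{eta w}, define two elements of $C^2(\Gamma,L^*)$ by
\[
\theta(\rho,\kappa)=\eta\cup\tilde\kappa+w\cup e,\qquad
\theta'(\kappa,\rho)=e\cup w-\tilde\kappa\cup\eta.
\]
\end{definition}

\begin{proposition}
\label{correction}
We have
\[
d\theta(\rho,\kappa)=\iota(\rho\cup\kappa)\qquad\text{and}\qquad d\theta'(\kappa,\rho)=\iota(\kappa\cup\rho).
\]
Moreover, $m\theta(\rho,\kappa)$ and $m\theta'(\kappa,\rho)$ are coboundaries in $C^2(\Gamma,L^*)$.
\end{proposition}

\begin{proof}
We use \eqref{eq:Leibniz} and the equations $d\eta=\iota\rho$, $dw=m\eta$, $d\tilde\kappa=me$ and $de=0$. They give
\begin{align*}
d\theta(\rho,\kappa)&=\iota\rho\cup\tilde\kappa-\eta\cup me+m\eta\cup e=\iota(\rho\cup\kappa),\\
d\theta'(\kappa,\rho)&=e\cup m\eta-me\cup\eta+\tilde\kappa\cup\iota\rho=\iota(\kappa\cup\rho),
\end{align*}
and also
\begin{align*}
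m\theta(\rho,\kappa)&=dw\cup\tilde\kappa+w\cup d\tilde\kappa=d(w\cup\tilde\kappa),\\
m\theta'(\kappa,\rho)&=d\tilde\kappa\cup w-\tilde\kappa\cup dw=d(\tilde\kappa\cup w).\qedhere
\end{align*}
\end{proof}

\section{The factor set}
\label{factor set}

Fix a decomposition of $\omega$ as in Proposition \ref{decomposition}. Choose an admissible field $L_0$ which contains the $x_i$ and is large enough for all of $\rho_j$, $\rho'_k$, $\kappa_{c_j}$ and $\kappa_{c'_k}$ to factor through $\Gamma_0=\Gal(L_0/K)$.

\begin{definition}
Let
\[
\varphi=\lambda-\sum_j\theta(\rho_j,\kappa_{c_j})-\sum_k\theta'(\kappa_{c'_k},\rho'_k)\in C^2(\Gamma_0,L_0^*).
\]
\end{definition}

\begin{proposition}
\label{phi}
The cochain $\varphi$ is a cocycle, and $m[\varphi]=m\alpha$ in $\Br(K)$.
\end{proposition}

\begin{proof}
Lemma \ref{dlambda} and Proposition \ref{correction} give
\[
d\varphi=\iota\Bigl(\omega-\sum_j\rho_j\cup\kappa_{c_j}-\sum_k\kappa_{c'_k}\cup\rho'_k\Bigr),
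\]
which is zero by Proposition \ref{decomposition}. The last assertion of Proposition \ref{correction} shows that $m\varphi$ differs from $m\lambda$ by a coboundary. By Lemma \ref{dlambda}, the cocycle $m\lambda$ represents $m\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The class $[\varphi]$ is split by $L_0$. By Proposition \ref{phi}, the difference $\alpha-[\varphi]$ lies in $\Br(K)[m]$. Lemma \ref{m torsion} shows that it is split by adjoining finitely many $m$th roots of elements of $K^*$. Adjoining these roots to $L_0$ produces an admissible field $L$ which splits $\alpha$.
\end{proof}

\begin{remark}
The proof exhibits the crossed product. Write $\alpha-[\varphi]$ as the class of $\sum_\ell\iota(\kappa_{y_\ell}\cup\kappa_{z_\ell})$, and let $L$ be generated over $L_0$ by $m$th roots of all the $y_\ell$ and $z_\ell$. Then $\alpha$ is the class of the algebra $\cD=\bigoplus_{s\in\Gal(L/K)}L\epsilon_s$, where
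\[
\epsilon_sx=s(x)\epsilon_s\quad(x\in L),\qquad
\epsilon_s\epsilon_t=\zeta^{\sum_\ell\kappa_{y_\ell}(s)\kappa_{z_\ell}(t)}\,\varphi(s,t)\,\epsilon_{st}.
\]
\end{remark}

\section{An example}

We compute the correction term for a Steinberg relation $\rho=\kappa_u\cup\kappa_{1-u}$. Choose $x$ and $y$ with $x^m=1-u$ and $y^m=u$, so that $y^m=\prod_{k=0}^{m-1}(1-\zeta^kx)$. For $s\in G_K$, let $i(s)$ be a non-negative integer representing $\kappa_{1-u}(s)$. Put
\[
\eta(s)=\prod_{k=0}^{i(s)-1}\frac{y}{1-\zeta^kx},\qquad
w=\prod_{k=1}^{m-1}(1-\zeta^kx)^{-k}.
\]
Any $m$ consecutive factors in the first product multiply to $1$, so $\eta(s)$ does not depend on the choice of $i(s)$. Substituting $s(x)=\zeta^{i(s)}x$ and $s(y)=\zeta^{\kappa_u(s)}y$, we find
\[
\frac{\eta(s)\,s(\eta(t))}{\eta(st)}=\zeta^{\kappa_u(s)\kappa_{1-u}(t)},\qquad
\frac{s(w)}{w}=\eta(s)^m.
\]
These are the two equations of Lemma \ref{eta w}, and Definition \ref{theta} now gives the correction terms in closed form. The element $w^{-1}$ is the cyclic quantum dilogarithm, whose role in Kummer theory is studied in \cite{CGZ}.

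Finally, local fields show that Corollary \ref{square}(1) is optimal. Let $K=\bbQ_p$ with $p\equiv1\pmod m$. Then $K$ contains $\mu_m$, and $K^*/K^{*m}$ has order $m^2$. So the field generated by the $m$th roots of all elements of $K^*$ has degree $m^2$ over $K$. By local class field theory \cite[XIII, \S3]{Serre}, it splits exactly the subgroup $\Br(K)[m^2]$ of $\Br(K)\cong\bbQ/\bbZ$. Hence $m^2$ cannot be replaced by any integer which does not divide $m^2$.

\end{document}
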